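\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{Proof}{\removelastskip\par\medskip
\noindent{\em Proof.} \rm}{\penalty-20\null\hfill$\square$\par\medbreak}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\hot}{\widehat{\otimes}}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}}
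\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title{Modularity of rigid Calabi-Yau threefolds over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every rigid Calabi-Yau threefold over a CM field is
modular. There is no hypothesis on the CM field, on the reduction of the
threefold, or on its residual Galois representations. In particular, a
rigid Calabi-Yau threefold over an imaginary quadratic field corresponds
to a Bianchi modular form of weight $4$.
\end{abstract}

\section{Introduction}

Let $X$ be a rigid Calabi-Yau threefold over a number field $K$. Thus
$X$ is smooth, projective and geometrically connected of dimension $3$,
and
\begin{enumerate}
\item $h^{0,1}(X)=h^{0,2}(X)=0$,
\item the canonical bundle of $X$ is trivial, and
\item $h^{2,1}(X)=0$.
\end{enumerate}
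The third Betti number of $X$ is then $2$, so for each prime $p$ the
group $H^3(X_{\bar K},\Q_p)$ gives a representation
$$\rho_{X,p}:G_K\longrightarrow GL_2(\Q_p).$$
Its determinant is $\epsilon^{-3}$, where $\epsilon$ is the cyclotomic
character. It is de Rham above $p$, with Hodge-Tate weights $\{0,3\}$ at
every embedding. If $v\nmid p$ is a place of good reduction, of norm
$q_v$, the trace of a geometric Frobenius element at $v$ is an integer
$t_3(v)$ independent of $p$. When $K$ has no real place, $\rho_{X,p}$
can be reducible, so we have to allow Eisenstein series.

\begin{conjecture}
Every rigid Calabi-Yau threefold $X$ over $K$ is modular: there is an
isobaric automorphic representation $\pi$ of $GL_2(\A_K)$, of parallel
weight $4$, whose Hecke polynomial at almost every $v$ is
$T^2-t_3(v)T+q_v^3$.
\end{conjecture}

For $K=\Q$, Dieulefait and Manoharmayum \cite{DM} proved this when $X$
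has good reduction at $3$ and $7$, or has good reduction at $5$ and
satisfies a condition on one trace. The proof of Serre's conjecture by
Khare and Wintenberger later removed these conditions (see \cite{D},
\cite{GY}). Serre's conjecture has been published for very few other
fields (see \cite{DP}). Beyond these, the results we know of concern
individual examples \cite{CSvS}, or give modularity only after an
uncontrolled extension of $K$. Over CM fields the latter is a theorem of
Boxer, Calegari, Gee, Newton and Thorne \cite{BCGNT}. Much more is
available for elliptic curves (\cite{AKT}, \cite{CN}, \cite{OAI}).

We prove the following:
\begin{theorem}\label{main}
Let $K$ be a CM field or a totally real field, and let $X$ be a rigid
Calabi-Yau threefold over $K$. Then $X$ is modular. The representation
$\pi$ is cuspidal if $\rho_{X,2}$ is absolutely irreducible. It is
unramified, with the predicted Hecke polynomial, at every place of good
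reduction.
\end{theorem}

\begin{remark}
We do not prove the conjecture over other number fields. The argument
needs the Galois representations attached to torsion cohomology classes
of $GL_n$, and these are known only over the fields in the theorem.
\end{remark}

The proof takes place at $p=2$. After a solvable base change,
$\rho_{X,2}$ is congruent to the representation of a modular elliptic
curve (Theorem~\ref{curve}). Three obstacles remain: the weights differ,
we have no control of $\rho_{X,2}$ above $2$, and the residual
representation may be trivial. For the first we use Harris's tensor
product trick (cf.\ \cite{BLGGT}, \cite{BCGNT}), which leads to
representations of rank $8$. The second is dealt with by
Theorem~\ref{local}, and the third by Theorem~\ref{lift}.

Theorem~\ref{lift} draws on several earlier ideas: the patching of
Calegari and Geraghty \cite{CG} in Scholze's ultrafilter form, patching
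at a point of characteristic zero as in the work of Newton and Thorne
and in \cite{AHTW2}, and the lifting method of Fakhruddin, Khare and
Patrikis \cite{FKP}. Dotto and Thorne \cite{DT} propagate modularity
through a space enlarged by auxiliary primes, and Thorne \cite{Th} uses
$p$-adic approximation after base change.

\section{Modularity of $p$-adic representations}

Let $p$ be any prime. We write $L$ for a finite extension of $\Q_p$,
enlarged whenever necessary, with integers $\cO$ and uniformizer
$\varpi$. Let $F$ be an imaginary CM field, with complex conjugation $c$
and maximal real subfield $F^+$, and put $F_\infty=F(\mu_{p^\infty})$.
A representation of $G_F$ is {\em automorphic} if it is attached to a
regular algebraic cuspidal representation of $GL_n(\A_F)$. By a solvable
extension we mean a tower of cyclic ones. Automorphy ascends and
descends in solvable extensions of CM or totally real fields, provided
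that the representation stays irreducible (\cite{ACC},
Proposition~6.5.13).

Let $k$ be a finite extension of $\Q_l$, and let $V,V'$ be $p$-adic
representations of $G_k$. If $l\ne p$, we write $V\sim V'$ when their
monodromy operators $\sN$ have the same Jordan type. If $l=p$, we write
$V\sim V'$ when their restrictions to some open subgroup are linked by a
finite chain of continuous families over connected affinoid spaces, all
of whose fibres are semistable, with the same labelled Hodge-Tate
weights and the same Jordan type of $\sN$. Twisting a direct summand by
an unramified character does not change the class. Indeed, on a small
open subgroup that character sends Frobenius to $\exp(a)$ with $a$
small, and we can use the family $\exp(ta)$.

\begin{theorem}\label{lift}
Let $n\ge2$, and let $r,r':G_F\to GL_n(\overline\Q_p)$ be continuous and
unramified almost everywhere. Assume the following:
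\begin{enumerate}
\item $r'$ is automorphic, and its Weil-Deligne representation at every
finite place is pure.
\item $r$ and $r'$ have the same semisimplified reduction, and
$r|_{G_{F_v}}\sim r'|_{G_{F_v}}$ for every finite place $v$.
\item $r$ and $r'$ are irreducible on $G_{F_\infty}$, and the elements
with distinct eigenvalues are dense in $r'(G_{F_\infty})$.
\item There is a $z\in G_F$ such that $r(z)$ and $r'(z)$ are scalar and
$\epsilon(z)$ has infinite order.
\end{enumerate}
Then $r$ is automorphic.
\end{theorem}

The proof is given in Section~\ref{sec:lift}, after three preparatory
subsections.

\subsection{}
We begin with the relation $\sim$.

\begin{lemma}\label{family}
Let $r_0,r_1:G_k\to GL_n(L)$ satisfy $r_0\sim r_1$. After enlarging $k$
and $L$, they are two fibres of a continuous matrix representation of
$G_k$ over a reduced, geometrically irreducible, closed analytic
subvariety of an open polydisc. If $l=p$, all fibres can be taken
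semistable with the same weights.
\end{lemma}
\begin{Proof}
Every element of $SL_n(L)$ is $g(1)$ for some $g\in SL_n(L[t])$ with
$g(0)=1$, so a change of basis can be made in a family over a disc.

Suppose that $l\neq p$. After enlarging $k$, the $r_i$ are given by
pairs $(\Phi_i,\sN)$ with $\Phi_i$ close to $1$. Write
$\Phi_1=\Phi_0\exp Z$, where $Z$ commutes with $\sN$, and take the
family $(\Phi_0\exp(tZ),\sN)$.

Suppose that $l=p$. After enlarging $k$, all the families in the chain
are trivial modulo $\varpi$. They map to the generic fibre of the
semistable lifting ring of the trivial representation. This space is
formally smooth over the stack of $(\varphi,\sN)$-modules (\cite{Ki},
Sections~3.2 and~3.3), in which the locus with a given Jordan type is
smooth. So $r_0$ and $r_1$ lie on a smooth connected locally closed
subvariety, and we take its closure.
\end{Proof}

\begin{theorem}\label{local}
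Let $l=p$, and let $V,V',V''$ be non-zero de Rham representations of
$G_k$. Suppose that $V$ and $V'$ have the same labelled Hodge-Tate
weights, and that all the Jordan blocks of their two monodromy operators
have the same size. Then there is an $H_0$ such that
$$V\oplus (V''\otimes\chi)\ \sim\ V'\oplus (V''\otimes\chi)$$
for every de Rham character $\chi$ with one labelled weight $\ge H_0$
and another $\le -H_0$.
\end{theorem}
\begin{Proof}
We may assume that $V,V',V''$ are semistable and that $\chi$ is a
product of powers of Lubin-Tate characters. Put $n=\dim V$.

Let $\cX$ be the Fargues-Fontaine curve of $\mathbb{C}_p^\flat$, and let
$\xi$ be a uniformizer of $B_{dR}^+$. For an affinoid $L$-algebra $A$, a
bundle on $\cX_A$ is a $\varphi$-equivariant family of finite projective
modules over the rings $B_I\hot A$, with $I$ a compact interval. Its
cohomology is that of the two-term complex $\varphi-1$, so $H^1$ is
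right exact. As $\hot A$ is exact, $H^0(\cO_\cX)=A$ and
$H^1(\cO_\cX)=0$. The point $\infty$ splits into divisors indexed by the
embeddings of $L$.

A filtered $(\varphi,\sN)$-module $D$ over $A$ gives a $G_k$-equivariant
bundle $\cE(D)$, whose completion at $\infty$ is
$D^+=B_{dR}^+\hot_kD_k$. Replacing $D^+$ by the lattice
$\mathrm{Fil}^0(D^+[1/\xi])$ gives a second bundle $\cV(D)$. We have
$\cV(D_{st}(V))=V\otimes\cO_\cX$. Conversely, if $\cV(D)$ is a trivial
bundle, its sections form a family of semistable representations whose
filtered modules are the fibres of $D$. (See \cite{FF}, Chapter~10; the
last assertion is checked on fibres.)

\step{Step 1: joining the filtered modules.}
Write the Weil-Deligne representations of $V$ and $V'$ as $(\Phi,\sN)$
and $(\Phi g,\sN)$, with $g$ in the centralizer $GL_{n'}(L[\sN])$ of
$\sN$. Since the weights agree, $\det g$ is a unit. After an unramified
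twist of $V'$, the image of $g$ in $GL_{n'}(L)$ has determinant $1$. Then
$g$ is a product of unipotent elements of the centralizer, so it is
joined to $1$ there by a polynomial path of determinant $1$. Join the
two filtrations in the same way. We get a $D$ over $A=L\langle t\rangle$
such that $\cW=\cV(D)$ has trivial determinant, and has the trivial
fibres $\cW_0=V\otimes\cO_\cX$ and $\cW_1=V'\otimes\cO_\cX$ at $t=0,1$.

\step{Step 2: making the bundle trivial.}
Fix two components $\infty_1\ne\infty_2$ of $\infty$. We claim that, over
a connected affinoid $Y$ containing $0$ and $1$, there are meromorphic
maps $\alpha:\cO_\cX\to\cW$ on the completion at $\infty_1$ and
$\beta:\cW\to\cO_\cX$ on the completion at $\infty_2$ with the following
properties. They vanish at $t=0,1$, and $\cW\oplus\cO_\cX$ becomes
trivial when its lattices at $\infty_1$ and $\infty_2$ are moved by
$1+\alpha$ and $1+\beta$.

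For large $a$, the bundle $\cE(D)(a)$ is generated by finitely many
sections. Indeed, near any given radius one can choose
$x\in\mathbb{C}_p^\flat$ so that the term $i=0$ dominates in
$\sum_{i\in\Z}p^{-ai}\varphi^i([x]e)$, for all $e$ in a basis of $D$
(cf.\ \cite{KL}, Section~6.2). So there are a line bundle $\cM$ of
positive degree on $\cX_L$ and a map $f:(\cM^{-1})^{\oplus m}\to\cW$
which is onto away from $\infty$. Two sections of $\cM$ with no common
zero give an exact sequence
$$0\to(\cM^{-1})^{\oplus m}\to\cO_\cX^{m+1}\to
\cM^{\otimes m}\cong\cO_\cX(h\infty_2)\to0 ,$$
which splits on the affine curve $\cX_L-\infty_1$. Let $\cF$ be its
push-out along $t(t-1)f$. Then $\cF$ is obtained from
$\cW\oplus\cO_\cX(h\infty_2)$ by a move $1+\alpha$ as above. The cokernel
of $\cO_\cX^{m+1}\to\cF$ is an extension of $\cW_0\oplus\cW_1$ by a sheaf
supported at $\infty$. Hence $H^1(\cF)=0$, and $\cF$ is generated by its
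sections away from $\infty$ and $t=0,1$.

Since $H^1(\cF)=0$, there are sections $s_1,\dots,s_n$ of $\cF$ which
restrict to bases of $\cW_0$ and $\cW_1$. Fix an interval $I$ covering a
fundamental domain for $\varphi$. The ring $B_I\hot A$ is Noetherian
\cite{Ke}. We can make the $s_i$ linearly independent at all of its
primes of height at most one, by induction on $i$. Suppose that this
holds for $s_1,\dots,s_{i-1}$. Then $s_1,\dots,s_i$ are dependent at only
finitely many primes of height one. None of these contains $\xi t(t-1)$,
because the sections are independent along $t=0,1$. Choose a section
$s'$ divisible by $t(t-1)$ which is independent of $s_1,\dots,s_{i-1}$ at
these primes, and generically independent of $s_1,\dots,s_i$. For all
but finitely many $\lambda\in L$ we can then replace $s_i$ by
$s_i+\lambda s'$.

Let $x$ be a Berkovich point at which $s_1\wedge\dots\wedge s_n$
vanishes, and let $x_0$ be its image in the spectrum of $B_I$. By
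Weierstrass preparation, the vanishing locus is finite over a connected
rational neighbourhood of $x_0$. The ring of this neighbourhood is a
principal ideal domain whose maximal ideals are the classical points
(\cite{FS}, Section~II.1). Rational localization is flat and the locus
has codimension at least two, so $x_0$ is classical. Thus $t(x)$ lies in
an untilt of $\mathbb{C}_p^\flat$, a field with residue field
$\overline\F_p$ and value group $p^\Q$. It follows that $x$ does not lie
over an interior point of the segment from $0$ to $1$ in the Berkovich
disc. Nor does it lie over $0$ or $1$. The same holds for the points of
$\infty_2$ at which the $\cW$-components $w_i$ of the $s_i$ fail to be a
basis. By compactness, some connected affinoid neighbourhood $Y$ of the
segment avoids the images of both loci.

Over $Y$ we have an exact sequence
$0\to\cO_\cX^n\to\cF\to\cO_\cX(h\infty_2)\to0$, as one sees by taking
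determinants. The inverse image of $\cO_\cX$ is a trivial bundle, since
$H^1(\cO_\cX)=0$. Its lattice at $\infty_2$ is spanned by $(0,1)$ and the
$s_i=(w_i,f_i)$. This proves the claim, with $\beta(w_i)=f_i$.

\step{Step 3: descent to a finite extension of $k$.}
Put $D'=D\oplus D_{st}(V''\otimes\chi)$, and let $\Xi$ be the lattice of
$\cV(D')=\cW\oplus (V''\otimes\cO_\cX)$. Regard the $\cO_\cX$ of Step~2 as
a direct summand of $V''\otimes\cO_\cX$. If $H_0$ is large, then
$D_{st}(V''\otimes\chi)^+$ is very small compared with
$V''\otimes B_{dR}^+$ at one component of $\infty$, and very large at
another. Take these to be $\infty_1$ and $\infty_2$. There are finitely
many possible pairs, and $\alpha,\beta$ do not depend on $\chi$. So for
large $H_0$ both $\alpha$ and $\beta$ preserve $D'^+$. Put
$\gamma=(1+\alpha)(1+\beta)$.

For large $e$, the sections of the bundle with lattice $\gamma\Xi$ form
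the kernel of the map of Banach spaces
$$\Theta_\gamma:H^0(\cE(D')(e\infty))\longrightarrow\xi^{-e}D'^+/\Xi,
\qquad s\longmapsto\gamma^{-1}s .$$
This map is onto, because that bundle is trivial, and it depends
continuously on $\gamma$. Now $\bar k$ is dense in $B_{dR}^+$ \cite{Co}.
We can therefore approximate $\alpha$ and $\beta$ by maps of the same
block shape with entries in $t(t-1)(k'\otimes\cO(Y))$, for a finite
extension $k'/k$. Let $\gamma'$ be the resulting automorphism of
$D'_{k'}$. By the open mapping theorem, a basis of $\ker\Theta_\gamma$
can be moved slightly into $\ker\Theta_{\gamma'}$. The determinant of the
new sections is an element of $\cO(Y)$ close to $1$, so they trivialize
the bundle with lattice $\gamma'\Xi$. This lattice belongs to the
filtration $\gamma'\mathrm{Fil}$ on $D'_{k'}$. As $\gamma'=1$ at
$t=0,1$, we obtain the required family of representations of $G_{k'}$.
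\end{Proof}

\subsection{}\label{sec:torsion}
We next need some facts about torsion classes. In this subsection we
assume:
\begin{itemize}
\item[(H)] $F$ contains an imaginary quadratic field $F_0$ in which $p$
splits, and every $p$-adic place of $F^+$ has local degree at most
$\frac12[F^+:\Q]$.
\end{itemize}
As in \cite{ACC}, let $X_U$ be the locally symmetric space of $GL_n/F$ of
neat level $U$, and let $\cV_\lambda$ be the $\cO$-local system of weight
$\lambda$. The dimension of $X_U$ is $d-1$, where $d=n^2[F^+:\Q]$. We
write $\Sigma$ for a finite, $c$-stable set of places outside which $U$
is maximal. We require that it contain the places above $p$ and above
the primes ramified in $F$, and that any rational prime with places both
inside and outside $\Sigma$ split in $F_0$.

For $v\nmid p$ and $\sigma\in W_{F_v}$, the coefficients of the
characteristic polynomial of $\sigma$ under the Tate-normalized local
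Langlands correspondence are elements of the integral Bernstein centre.
We write $\st_v(\sigma)$ for the trace. The following is due to Scholze
\cite{Sch} and, at the places in $R$, to Hevesi \cite{He}. (One passes
from constant coefficients to $\cV_\lambda$ by Hochschild-Serre.)

\begin{theorem}\label{det}
Let $R\subset\Sigma$ consist of places whose residue characteristics are
different from $p$, unramified in $F$ and split in $F_0$. Let $T$ be the
algebra of endomorphisms of $H^*(X_U,\cV_\lambda/p^m)$ generated by the
Hecke operators outside $\Sigma$ and the above central elements at $R$.
There are an ideal $J$, nilpotent of exponent bounded in terms of $n$ and
$F$, and a continuous $n$-dimensional determinant of $G_{F,\Sigma}$ over
$T/J$. Its characteristic polynomials are the Hecke polynomials at
Frobenius elements outside $\Sigma$, and the above polynomials on
$W_{F_v}$ for $v\in R$.
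\end{theorem}

Fix a non-principal ultrafilter on the positive integers $N$. Limits, and
the words `almost all $N$', refer to it. Let $\cG=\prod_NG_F$, which
contains $G_F$ diagonally, and suppose that sets $\Sigma_N$ are given.
Call a bounded function from $\cG$ to a finite-dimensional $L$-vector
space a {\em limit function} if, modulo any lattice, it has the form
$(g_N)\mapsto\lim f_N(g_N)$ with $f_N$ continuous on $G_{F,\Sigma_N}$.

Consider a representation of $\cG$ over an Artinian local $L$-algebra,
whose reduction is absolutely irreducible and whose trace is a limit
function. Its entries are linear combinations of finitely many translates
of the trace, so they are limit functions too. An identity which holds
for all sequences holds for almost all $N$. Therefore:
\begin{itemize}
\item[($*$)] the representation preserves a lattice, and modulo each
$p^e$ it is the limit of continuous representations of the groups
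$G_{F,\Sigma_N}$. Almost all of these agree with it on a given $G_{F_v}$,
since that group is topologically finitely generated.
\end{itemize}

For $v|p$, let $\mathfrak J_h\subset\Z_p[[G_{F_v}]]$ be the common
annihilator of the semistable representations with weights in $[-h,h]$.
By compactness, a finite module killed by $\mathfrak J_h$ is a quotient
of a lattice in such a representation. So, by Liu's theorem \cite{Liu},
a $p$-adic representation killed by $\mathfrak J_h$ is semistable with
weights in $[-h,h]$.

Let $\psi_N$ be a homomorphism from the Hecke algebra outside $\Sigma_N$
to $\cO/p^{e_N}$, where $\lim e_N=\infty$. We say that $\psi=(\psi_N)$
{\em occurs} in a sequence of Hecke modules $H_N$, finitely generated
over $\cO$, if the ideals $\psi_N(\mathrm{Ann}\,H_N)$ tend to zero. It
occurs in an extension if and only if it occurs in the submodule or in
the quotient. It occurs in $H_N$ if and only if it occurs in
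$H_N/p^{m_N}$ for some $m_N$. It never occurs in modules killed by a
fixed power of $p$.

Suppose that $\psi$ occurs in $H^*(X_{U_N},\cV_\lambda)$, where $U_N$ is
Iwahori above $p$. After lowering $e_N$, Theorem~\ref{det} attaches a
determinant to $\psi_N$. The limit of these comes from a semisimple
representation $r_\psi:\cG\to GL_n(\overline\Q_p)$. The next result is a
form of the local-global compatibility of A'Campo, Hevesi, Thorne and
Whitmore \cite{AHTW}. We derive the form we need by the degree shifting
argument of \cite{ACC} and \cite{CN}.

\begin{proposition}\label{lgc}
Suppose that $r_\psi$ is irreducible. Let $l$ be a prime which splits
completely in $F$ and is prime to almost all $\Sigma_N$, and suppose that
for $w|l$ no two eigenvalues of $r_\psi(\mathrm{Frob}_w)$ have ratio $l$.
Then $r_\psi$ is semistable at each $v|p$, with weights in an interval
$[-h,h]$ depending only on $F$, $n$ and $\lambda$.
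\end{proposition}
\begin{Proof}
We omit the index $N$. First, $\psi$ does not occur in the cohomology of
the Borel-Serre boundary of $X_U$, whatever the level and the
coefficients at $p$. Indeed, up to a nilpotent ideal of bounded exponent,
the determinants attached to that cohomology are products of determinants
of smaller dimension (cf.\ \cite{NT}, Sections~3 and~4). So the image of
$r_\psi$ would satisfy the Amitsur-Levitzki identity of degree $2n-2$,
contrary to irreducibility.

By Poincar\'e duality we may therefore assume, after dualizing $r_\psi$
if necessary, that $\psi$ occurs in a degree $\ge(d-1)/2$. Let $\bar v$
be the place of $F^+$ below $v$, let $S_1$ be the set of the other
$p$-adic places of $F^+$, and let $\cV$ be the factor of $\cV_\lambda$ at
$\bar v$. Let $\widetilde X$ be a locally symmetric space of $U(n,n)$,
with Iwahori level at $\bar v$, whose Siegel stratum has an open and
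closed part $X^P$ fibred over $X_U$. Let $\mathcal N$ be the unipotent
radical of the Siegel parabolic. The Hecke algebra of $U(n,n)$ acts on
the cohomology of $X^P$ through that of $GL_n$, and $\psi$ corresponds to
$$\widetilde r=r_\psi\oplus r_\psi^{c,\vee}\epsilon^{1-2n}.$$
We twist by a power of $\epsilon$, chosen in a fixed finite range, so that
two things hold. The weight of $\cV$ is dominant for $U(n,n)$, and so
gives a local system $\widetilde\cV$. And for $w|l$, no two eigenvalues of
$\widetilde r(\mathrm{Frob}_w)$ have ratio $l$.

Let $q$ be the largest degree such that $\psi$ occurs in
$H^q(X_{U'},\cV\otimes W)$, where $U'$ is obtained by shrinking $U$ at
$S_1$, and $W$ is a lattice with a continuous action of $U'_{S_1}$. Both
$U'$ and $W$ may depend on $N$. Choose $m$ so that $\psi$ occurs in
$H^q(X_{U'},\cV\otimes W/p^m)$. Shrink $U'$ until it acts trivially on
$W/p^m$, and until $R\Gamma(\mathcal N(\cO_{S_1}),\cO/p^m)$ is the direct
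sum of its cohomology groups with trivial action (\cite{CN},
Section~2.3). The homological Hochschild-Serre spectral sequence involves
only degrees $\ge q$ at the new level. So, by maximality, $\psi$ occurs in
$H^q(X_{U'},\cV/p^m)$. We rename $U'$ as $U$.

Since $\cV$ is a direct summand of
$R\Gamma(\mathcal N(\cO_{\bar v}),\widetilde\cV)$, the spectral sequence
$$E_2^{a,b}=H^a\bigl(X_U,\cV\otimes H^b(\mathcal N(\cO_{S_1}),\cO)\bigr)$$
converges to a direct summand of $H^*(X^P,\widetilde\cV)$. It maps to its
analogue $\overline E$ with coefficients $\cO/p^m$, which degenerates. By
(H), the rank of $\mathcal N(\cO_{S_1})$ is at least $d-q$, so $\psi$
occurs in $\overline E{}_2^{q,d-q}$. It does not occur in any $E_2^{a,b}$
with $a>q$. Hence it occurs in the image of the permanent cycles of
$E_2^{q,d-q}$, and this image is a quotient of $E_\infty^{q,d-q}$. Thus
$\psi$ occurs in $H^d(X^P,\widetilde\cV)$. By the first paragraph it
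occurs in the image of $H^d_c(X^P,\widetilde\cV)$, which is a subquotient
of $H^d(\partial\widetilde X,\widetilde\cV)$.

Let $\Delta$ be the Hecke operator $\prod_{w|l}\prod_{i\ne j}
(x_{w,i}/x_{w,j}-l)$, written in terms of Satake parameters. By
\cite{AHTW}, Section~2.2, a fixed power of a fixed non-zero multiple of
$\Delta$ kills $H^i(\widetilde X,\cO/p^m)$ for $i<d$ and
$H_c^i(\widetilde X,\cO/p^m)$ for $i>d$, for all $m$ and all levels
maximal at $l$. By Hochschild-Serre and duality, the same holds for
$\widetilde\cV/p^m$. So $\psi$ occurs neither in
$H^{d+1}_c(\widetilde X,\widetilde\cV)$ nor in the torsion of
$H^d(\widetilde X,\widetilde\cV)$. It therefore occurs in the torsion-free
quotient of $H^d(\widetilde X,\widetilde\cV)$.

By Franke's Eisenstein spectral sequence \cite{Fr}, the space
$H^d(\widetilde X,\widetilde\cV)[1/p]$ has a filtration of bounded length
with semisimple graded pieces. Its eigensystems come from cohomological
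cuspidal representations of Levi subgroups, with Iwahori-fixed vectors at
$\bar v$. Their Galois representations are de Rham above $\bar v$, with
the expected weights and the expected semisimplified Weil-Deligne
representations. This is \cite{ACC}, Theorem~2.3.3, for the unitary
factor, and \cite{AHTW}, Theorem~1.2.1, for the linear factors. So they
are semistable with bounded weights. Thus $\psi$ occurs in a reduced,
$\cO$-flat Hecke algebra in which $\tr(gj)=0$ for all $g\in G_F$ and
$j\in\mathfrak J_h$. By ($*$), we get
$\tr(\widetilde r(g)\widetilde r(j))=0$ for all $g\in\cG$. As
$\widetilde r$ is semisimple, $\widetilde r(j)=0$.
\end{Proof}

\subsection{}
When the residual representation is small, we cannot bound the cohomology
at the usual Taylor-Wiles levels. Instead of raising the level, we shall
deform the maximal level structure. The deformation corresponds to the
relation $\tau=1+n!\,s\phi$ between inertia and Frobenius.

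\begin{lemma}\label{deform}
Given $N$, put $\Lambda_N=(\cO/p^N)[s]/(s^N)$. Let $v$ be a place whose
norm $q$ is congruent to $1$ modulo a power of $p$ which is large enough
in terms of $n$ and $N$. Let $\phi\in W_{F_v}$ be a Frobenius element,
let $\tau$ generate the maximal pro-$p$ quotient of inertia, and put
$G=GL_n(F_v)$. There is a smooth $\Lambda_N[G]$-module $\Pi_v$ of depth
zero, free over $\Lambda_N$, such that
$\Pi_v/s\cong(\cO/p^N)[G/GL_n(\cO_{F_v})]$, and on which
\begin{equation}\label{relation}
\st_v(\phi^a\tau)=\st_v(\phi^a)+n!\,s\,\st_v(\phi^{a+1})
\qquad(a\in\Z).
\end{equation}
\end{lemma}
\begin{Proof}
Let $\Lambda'=(\cO/n!p^N)[s]/(s^N)$, and choose $j$ so that
$(1+n!sx)^{p^j}=1$ in $\Lambda'[x]$. We assume that $(q-1)/p^j$ is even
and is zero in $\Lambda'$. Let $\mathrm{Iw}$ be the Iwahori subgroup, and
let $\mathrm{Iw}_j$ be the kernel of the map
$\mathrm{Iw}\to(\Z/p^j)^n$ given by the diagonal entries.

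Consider the presentation of the Hecke algebra of $\mathrm{Iw}_j$ over
$\Lambda'$ by braid and quadratic relations \cite{Vi2}. We have $q=1$, and
the linear term of each quadratic relation is a multiple of $(q-1)/p^j$.
So this algebra is the group algebra of $(\Z\times\Z/p^j)^n\rtimes S_n$.
Let $x_i$ and $y_i$ be the generators of the $i$-th factor which
correspond to $\phi$ and $\tau$ by class field theory. Then
$\st_v(\phi^a\tau^b)$ acts on $\Lambda'[G/\mathrm{Iw}_j]$ as
$\sum_ix_i^ay_i^b$.

The elements $y_i(1+n!sx_i)^{-1}$ give a second action of $(\Z/p^j)^n$ on
$\Lambda'[G/\mathrm{Iw}_j]$, normalized by $S_n$. It agrees with the first
modulo $s$, so the module is free over the group algebra for this action
too. The module $\mathcal I$ of coinvariants is therefore free over
$\Lambda'$. It carries an action of $G\times S_n$, it satisfies
(\ref{relation}), and modulo $n!s$ it is the permutation module on
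$G/\mathrm{Iw}$.

Lifting a basis, identify $\mathcal I$ with $\Lambda'[G/\mathrm{Iw}]$ as a
$\Lambda'$-module. For $w\in S_n$, write $w_s$ for its action on
$\mathcal I$ and $w_0$ for its usual action. These agree modulo $n!s$, so
$$\sum_{w}w_sw_0^{-1}=n!\,(1+sZ)$$
for some endomorphism $Z$. The left side intertwines the two actions.
Hence the automorphism $1+sZ$ intertwines them modulo $p^N$. Let $\Pi_v$
be the image of $\sum_ww_s$ on $\mathcal I/p^N$. The image of $\sum_ww_0$
is $\Lambda_N[G/GL_n(\cO_{F_v})]$, a direct summand as a
$\Lambda_N$-module. So $\Pi_v$ is free and has the stated reduction.
\end{Proof}

\subsection{}\label{sec:lift}
We now prove Theorem~\ref{lift}.

\step{Step 1: a parameter space.}
Choose lattices so that $r$ and $r'$ take values in $GL_n(\cO)$ and agree
modulo $\varpi$. Let $\Gamma_0$ be the image of $(r',r,\epsilon)$. We shall
repeatedly replace $F$ by a solvable CM extension which has prescribed
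completions at finitely many places and is linearly disjoint from a given
finite extension (\cite{CHT}, Lemma~4.1.2). A compact $p$-adic Lie group
has open Frattini subgroup, so we can do this without changing
$\Gamma_0$. In this way we may assume that (H) holds, and that the
representation $\pi'$ giving $r'$ has Iwahori-fixed vectors above $p$.
Let $S$ consist of the places above $p$ and those where $r$ or $r'$
ramifies.

Take the product of the varieties given by Lemma~\ref{family} for
$v\in S$ and of an open unit disc with coordinate $u$. It is irreducible.
It has a point $y_0$ giving $r'$, at which $u=0$, and a point $y_1$ giving
$r$, at which $u=\varpi$. Its normalization is connected, so its
intersection with a large closed polydisc has an irreducible component
$Y_0$ containing both points. Let $Y$ be its intersection with a strictly
larger closed polydisc. Let $A$ be the ring of power-bounded functions on
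$Y$, let $I\subset A$ be the ideal of $\{y_0,y_1\}$, and let $B=\cO(Y_0)$.
Then $B$ is a domain, and the image of $A$ in $B$ is relatively compact.
For $v\in S$ we have a continuous representation $\rho_v$ over $A$ of an
open subgroup of $G_{F_v}$, which equals $(r',r)$ modulo $I$.

Define a compact subgroup of $GL_n(A)\times\Z_p^\times$ by
$$\Gamma=\{(g,x)\in GL_n(\cO[[u]])\times\Z_p^\times:
(g(0),g(\varpi),x)\in\Gamma_0\}.$$
It maps onto $\Gamma_0$ with pro-$p$ kernel
$1+u(u-\varpi)M_n(\cO[[u]])$. By hypothesis~3, the $A$-span of the $g$
with $(g,1)\in\Gamma$ contains $p^aM_n(A)$ for some $a$. By hypothesis~4,
$\Gamma$ contains an element $(g,\epsilon(z))$ with $g$ scalar. Put
$$b=a+v_p(\epsilon(z)-1),\qquad e_0=2b+1+v_p(n!).$$
These numbers do not change when we extend $F$. Let $\overline\Gamma$ be
the image of $\Gamma$ in $GL_n(A/p^{e_0}I)\times\Z_p^\times$. It is an
extension of $\Gamma_0$ by a finite $p$-group.

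\step{Step 2: a first approximation.}
We claim that, after extending $F$, there is a surjection
$(\rho_{e_0},\epsilon):G_{F,S}\to\overline\Gamma$ which lifts
$(r',r,\epsilon)$, with $\rho_{e_0}$ equal to $\rho_v$ modulo $p^{e_0}I$ on
$G_{F_v}$ for each $v\in S$. (At the places of an extension we use
$\Gamma$-conjugates of the original $\rho_v$.)

Form a tower of permitted extensions whose union has algebraically closed
completions at all places. The union has cohomological dimension at most
$1$, so a lift exists over it, and hence over some finite layer. Split
embedding problems with nilpotent kernel over number fields have
surjective solutions (\cite{NSW}, Section~9.6), so the lift can be taken
to be onto. Its ramification outside $S$ is finite. It agrees with
$\rho_v$ on an open subgroup of $G_{F_v}$, since $I/p^{e_0}I$ is discrete.
One more extension proves the claim. From now on $F$ is fixed.

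\step{Step 3: auxiliary primes.}
Write $\rho$ for $\rho_{e_0}$ modulo $p^{b+1}$. Let $W=M_n(I/p^{b+1}I)$
with the adjoint action, and let $W^*=\mathrm{Hom}(W,\mu_{p^\infty})$.
Suppose that a cocycle $\eta:G_{F,S}\to W^*$ satisfies
\begin{equation}\label{test}
\langle\eta(\sigma),I\rho(\sigma)\rangle=0
\end{equation}
for all $\sigma\in G_{F_\infty}$. Then its class is killed by $p^b$. To see
this, let $H=G_{F_\infty}\cap\ker\rho$. Comparing $h\sigma$ with $\sigma$
for $h\in H$, we find that $\eta(h)$ kills every $I\rho(\sigma)$, and so
kills $p^aW$. Thus $p^a\eta$ is inflated from $G_F/H$. This group has a
central element acting on $W^*$ as $\epsilon(z)$, so $\epsilon(z)-1$ kills
the class of $p^a\eta$. The same argument shows that a class
$\eta\in H^1(G_{F,S},\ad r'(1))$, with coefficients in $L$, is zero if
$\tr(\eta(\sigma)r'(\sigma))=0$ for all $\sigma\in G_{F_\infty}$.

All cocycles $G_{F,S}\to W^*$ factor through one finite quotient of
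$G_{F,S}$, and $H^1(G_{F,S},\ad r'(1))$ is finite-dimensional. So in both
statements it suffices to test finitely many elements
$\sigma_1,\dots,\sigma_m\in G_{F_\infty}$. This is an open condition on
the $\sigma_i$. By hypothesis~3 we may assume that each $r'(\sigma_i)$ and
each $r'(c\sigma_ic^{-1})$ has distinct eigenvalues.

Choose a neat level $U$, Iwahori above $p$, with $\pi'^U\ne0$. Let
$S'\supset S$ be the set of all places above a finite set of primes,
including the primes ramified in $F$, such that $U$ is maximal outside
$S'$. For each $N$ choose a set $Q_N$ of $m$ places of degree one, outside
$S'$ and with distinct residue characteristics, whose Frobenius elements
$\phi_{i,N}$ tend to $\sigma_i$ in $G_{F,S'}$. We require that
$\phi_{i,N}=\sigma_i$ in the finite quotient above, that the norms be $1$
modulo $p^{N+b+1}$, and that Lemma~\ref{deform} apply. Choose elements
$\tau_{i,N}$ as in that lemma. Put $\Sigma_N=S'\cup Q_N\cup Q_N^c$.

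\step{Step 4: a global family.}
Fix $N\ge e_0$, and omit it from the notation. We construct, for
$e_0\le e\le N$, representations $\rho_e:G_{F,S\cup Q}\to GL_n(A/p^eI)$
which are congruent to $\rho_{e_0}$ modulo $p^{e_0-b}I$, are conjugate to
$\rho_v$ under $1+pM_n(I)$ at each $v\in S$, and satisfy
\begin{equation}\label{dehn}
\rho_e(\tau_i)=1+n!\,s_i\,\rho_e(\phi_i)\qquad
\text{for some } s_i\in p^{b+1}I .
\end{equation}
We start with $s_i=0$.

Given $\rho_e$ with $e<N$, choose local lifts of the same form to
$A/p^{e+b+1}I$. At $Q$ this is done by lifting $\rho_e(\phi_i)$ and using
(\ref{dehn}). Let $\cL$ be the Selmer condition on $W$ which is zero at
$S$, and which at $Q$ consists of the classes of cocycles $\kappa$ with
$\kappa(\tau_i)\in I\rho(\phi_i)$. The obstruction to a global lift which
differs from the local ones by classes in $\cL$ is an element
$o\in H^2_\cL(W)$. By Poitou-Tate duality, applied to the finite
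submodules of $W$, this group is dual to $H^1_{\cL^\perp}(W^*)$. The
latter consists of the classes on $G_{F,S}$ which satisfy (\ref{test}) at
every $\sigma_i$. Hence $p^bo=0$.

Now the natural map
$$M_n(p^eI/p^{e+b+1}I)\longrightarrow M_n(p^{e-b}I/p^{e+1}I)$$
is multiplication by $p^b$ on $W$. So $p^bo$ is the obstruction to lifting
$\rho_e$ modulo $p^{e-b}I$ to $A/p^{e+1}I$, with the same local conditions,
and we obtain $\rho_{e+1}$. It satisfies (\ref{dehn}) with $n!s_i$ changed
by an element of $p^{e-b}I$; the cross terms vanish because
$s_i\in p^{b+1}I$.

Take $e=N$ and pass to the limit in $B$. We get elements $s_i\in B$
vanishing at $y_0$ and $y_1$, hence a map from
$\Lambda=\cO[[s_1,\dots,s_m]]$ to $B$, and a representation
$$\rho_B:\cG\longrightarrow GL_n(B).$$
It satisfies (\ref{dehn}) for the elements $\phi_i=(\phi_{i,N})$ and
$\tau_i=(\tau_{i,N})$ of $\cG$, and it is conjugate to $\rho_v$ on
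$G_{F_v}$ for $v\in S$. Its fibres at $y_0$ and $y_1$ are $r'$ and $r$,
viewed as representations of $\cG$ through $(g_N)\mapsto\lim g_N$.

\step{Step 5: patching.}
Let $\lambda$ be the weight of $\pi'$, put
$\Lambda(N)=\Lambda/(p^N,s_1^N,\dots,s_m^N)$, and put
$G_Q=\prod_{v\in Q_N}GL_n(F_v)$. For a smooth $\Lambda(N)[G_Q]$-module
$\Pi$ define
$$C(\Pi)=R\mathrm{Hom}_{\Lambda(N)[GL_n(F)]}\Bigl(
\text{c-Ind}_{U^{Q}\times G_Q}^{GL_n(\A_F^\infty)}
(\cV_\lambda^\vee\otimes\Pi),\ \Lambda(N)\Bigr).$$
If $\Pi=\Lambda(N)[G_Q/U']$, this computes the cohomology of $X_{U^QU'}$
with coefficients in $\cV_\lambda\otimes\Lambda(N)$. If $\Pi$ is free over
$\Lambda(N)$, its formation commutes with reduction modulo ideals, as one
sees from a free resolution of $\Z$ over $\Z[GL_n(F)]$.

Put $C_N=C(\bigotimes_{v\in Q_N}\Pi_v)$, with $\Pi_v$ as in
Lemma~\ref{deform}. Modulo $(s_1,\dots,s_m)$ it is
$R\Gamma(X_U,\cV_\lambda/p^N)$. So $C_N$ has a minimal model by finite free
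modules whose ranks do not depend on $N$. The limit of these models is a
perfect complex $C_\infty$ over $\Lambda$, and
$C_\infty/(s_1,\dots,s_m)=R\Gamma(X_U,\cV_\lambda)$.

Let $T_N$ be the $\Lambda(N)$-algebra of endomorphisms of $C_N$, in the
derived category, generated by the operators of Theorem~\ref{det} with
$R=Q_N\cup Q_N^c$. Let $U'$ be the principal congruence subgroup of level
$Q_N$. A module of depth zero has a resolution by direct sums of copies of
$\Lambda(N)[G_Q/U']$ (\cite{Vi1}, Section~II.5). So the annihilator of the
cohomology of $X_{U^QU'}$ acts nilpotently on $C_N$, with bounded exponent.
Theorem~\ref{det} then gives a determinant of $G_{F,\Sigma_N}$ over
$T_N/J_N$, with $J_N$ nilpotent of bounded exponent.

Chain maps and homotopies have limits, so $\prod_NT_N$ acts on $C_\infty$
in the derived category. Its image $T_\infty$ is a finite
$\Lambda$-algebra, and $T_\infty^{red}$ carries a determinant of $\cG$. Each
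finite quotient of $T_\infty^{red}$ is a quotient of $T_N/J_N$ for almost
all $N$. It follows that $T=T_\infty^{red}[1/p]$ is generated over
$\Lambda[1/p]$ by traces, and that in each Artinian quotient of $T$ the
trace is a limit function. By Nakayama's lemma, the points of $T$ with all
$s_i=0$ correspond to the eigensystems in $H^*(X_U,\cV_\lambda)[1/p]$.

Let $x$ be the point given by $\pi'$, and put $l_0=n[F^+:\Q]-1$. An
eigensystem with irreducible Galois representation occurs only in cuspidal
cohomology, and hence in an interval of degrees of length $l_0$ (see the
proof of \cite{ACC}, Theorem~2.4.10). By \cite{CG}, Lemma~6.2,
\begin{equation}\label{lower}
\dim\widehat T_x\ \ge\ m-l_0 .
\end{equation}
Fix a prime $l$ which splits completely in $F$ and is prime to $S'$. The
hypotheses of Proposition~\ref{lgc} hold at $x$, by purity, and so they
hold on a Zariski neighbourhood of $x$. As $T$ is reduced, the identities
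$\tr(gj)=0$ for $g\in\cG$ and $j\in\mathfrak J_h$ hold in $T_x$. So the
representation over each $T/\mathfrak m_x^e$ is semistable above $p$. The
same is true over $B/\mathfrak m_{y_0}^e$, because $B$ is reduced.

\step{Step 6: comparison.}
Let $P$ be the polynomial ring over $\Lambda[1/p]$ with one variable for
each element of $\cG$. It maps to $T$ and to $B$ by taking traces. Let
$R_e$ be its image in $T/\mathfrak m_x^e\times B/\mathfrak m_{y_0}^e$, an
Artinian local $L$-algebra. We claim that the tangent space of $R_e$ has
dimension at most $m-l_0$.

Since $r'$ is absolutely irreducible, the traces in $R_e$ come from a
representation. It is semistable above $p$, being contained in the sum of
two such representations. A tangent vector is thus determined by the
derivatives $\dot s_i\in L$ and by the class of a cocycle
$\kappa:\cG\to\ad r'$, to which ($*$) applies. Purity gives $H^1_g=H^1_f$ at
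the places above $p$, and $H^1=H^1_f$ at the other finite places. So
$\kappa$ lies in $H^1_f$ at every $v\in S'$.

The norms of the auxiliary primes tend to $1$, so $\kappa(\tau_i)$ commutes
with $r'(\sigma_i)$. By (\ref{relation}) and (\ref{dehn}),
$$\tr\bigl(r'(\sigma_i)^j\kappa(\tau_i)\bigr)
=n!\,\dot s_i\tr\bigl(r'(\sigma_i)^{j+1}\bigr)\qquad(j\in\Z).$$
As $r'(\sigma_i)$ has distinct eigenvalues,
$\kappa(\tau_i)=n!\,\dot s_i\,r'(\sigma_i)$. The same argument shows that
$\kappa$ vanishes on inertia at the places of $Q_N^c$.

Now pair $\kappa$ with a class $\eta\in H^1_f(F,\ad r'(1))$. By ($*$) we may
apply global reciprocity modulo each power of $p$, for almost all $N$. In
the limit we get
$$\sum_i u_i\,\dot s_i\,\tr\bigl(\eta(\sigma_i)r'(\sigma_i)\bigr)=0,$$
where the units $u_i$ depend only on the choice of the $\tau_{i,N}$. By
Step~3 these are $h^1_f(\ad r'(1))$ independent conditions on $(\dot s_i)$.
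If all the $\dot s_i$ vanish, then $\kappa$ comes from a class in
$H^1_f(F,\ad r')$. The tangent space therefore has dimension at most
$m-h^1_f(\ad r'(1))+h^1_f(\ad r')$. By the Greenberg-Wiles formula this
equals
$$m+1+\tfrac12n(n-1)[F:\Q]-n^2[F^+:\Q]=m-l_0 ,$$
which proves the claim.

Thus $\varprojlim R_e$ is a quotient of a power series ring over $L$ in
$m-l_0$ variables. It maps onto $\widehat T_x$, and by (\ref{lower}) this
map is an isomorphism. So an element of $P$ which vanishes in $T$ vanishes
in $\widehat B_{y_0}$, and hence in the domain $B$. Evaluating at $y_1$, we
obtain a point of $T$ with all $s_i=0$ and with representation $r$. It
comes from an eigensystem in $H^*(X_U,\cV_\lambda)[1/p]$, which is cuspidal
because $r$ is irreducible. This proves Theorem~\ref{lift}.
\hfill$\square$

\subsection{}
It remains to find a modular lift of the residual representation. The
argument is a variant of the $2$-$3$ switch of Allen, Khare and Thorne
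\cite{AKT}.

\begin{theorem}\label{curve}
Let $K$ be an imaginary CM field, let $\overline\rho:G_K\to GL_2(\F_2)$ be
continuous, and let $\mathcal P$ be a finite set of primes. There are a
solvable CM extension $F/K$ containing $\zeta_3$ and a modular elliptic
curve $E/F$ such that $E[2]\cong\overline\rho|_{G_F}$, and such that $E$
has potentially multiplicative reduction at every place above
$\mathcal P$.
\end{theorem}
\begin{Proof}
We may assume that $3\in\mathcal P$ and $\zeta_3\in K$. Fix an elliptic
curve $E_0/\Q$ with multiplicative reduction at $3$ and surjective mod $3$
representation. Let $Z$ be the twist of $X(6)$ which classifies elliptic
curves $E$ with symplectic isomorphisms $E[2]\cong\overline\rho$ and
$E[3]\cong E_0[3]$. It has genus one, and its Jacobian $J$ has an equation
$y^2=x^3+\delta$. The commutator subgroup of $PSL_2(\Z/6)$ acts on $X(6)$
by translations, and simply transitively on the twelve cusps. So $Z$ is
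induced from its scheme of cusps, which is a torsor under
$J[\sqrt{-3}]\times J[2]$. Let $(\xi_3,\xi_2)$ be its class.

Adjoin to $K$ the twelfth roots $w$ of $\delta/\delta^c$. They have
absolute value $1$ in every complex embedding, so the field remains CM. As
$\delta/w^6$ is real, $J$ now descends to $K^+$. Decomposing under
$\mathrm{Gal}(K/K^+)$, we write $\xi_3$ as a sum of two classes defined over
$K^+$, one for $J$ and one for its quadratic twist. The map
$(P_1,P_2)\mapsto P_1+\zeta_3P_2$ identifies $J[2]^2$ with
$\mathrm{Res}_{K/K^+}J[2]$. So $\xi_2=\xi'+\zeta_3\xi''$, with $\xi'$ and
$\xi''$ defined over $K^+$.

These four classes give finite torsors $\Xi_i$ inside curves $Z_i$ of genus
one over $K^+$, and a $K$-morphism $\prod Z_i\to Z$ taking $\prod\Xi_i$ to
the cusps. Each $\Xi_i$ has a point at every real place, because $3$ is odd
and $H^1(\mathbb{R},J[2])=0$. Let $m_i$ be $3$ for the first two classes and
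$2$ for the others. The divisor class of $m_iP$, for $P\in\Xi_i$, does not
depend on $P$, and so is Galois invariant. Its Brauer obstruction is
trivial at the real places. After a solvable totally real extension, the
class comes from a line bundle over $K^+$, and $\Xi_i$ has a point at every
place above $\mathcal P$.

By weak approximation in the linear system, choose a rational divisor in
this class which consists of $m_i$ distinct real points at each real place,
and is close to some $m_iP$ at each place above $\mathcal P$. Its points are
defined over a solvable totally real field. Taking one point for each $i$,
we get a point of $Z$ over a solvable CM extension $F$, close to a cusp at
every place above $\mathcal P$. For a general choice it is not a cusp, and
it gives the curve $E$.

The group $GL_2(\F_3)$ is generated by the conjugates of complex
conjugation. So the image of $G_{F^+}$ on $E_0[3]$ is $GL_2(\F_3)$, and over
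the Galois closure of $F$ the image is $SL_2(\F_3)$. An elliptic curve over
a totally real field with such a mod $3$ image is modular \cite{FLS}, so
$E_0$ is modular over $F^+$, and hence over $F$. Moreover $E_0[3]$ is
absolutely irreducible over $F=F(\zeta_3)$, and a Frobenius element of
order $4$ shows that it is decomposed generic. Both $E$ and $E_0$ are
potentially multiplicative above $3$, and $E[3]\cong E_0[3]$. These are the
hypotheses under which \cite{CN}, Theorem~5.2, transfers modularity from
$E_0$ to $E$.
\end{Proof}

\section{Proof of the main theorem}

Put $\rho=\rho_{X,2}$, with coefficients extended to $\overline\Q_2$. If
$\rho$ is reducible on some open subgroup, then, as its weights are
distinct, its semisimplification is a sum of two characters or is induced
from a character of a quadratic extension. These characters are de Rham, so
they come from algebraic Hecke characters, and the theorem is classical.

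We therefore assume that $\rho$ is irreducible on every open subgroup. It
suffices to prove that $\rho$ is automorphic over some solvable CM
extension of $K$. The assertion about places of good reduction then follows
from local-global compatibility up to semisimplification \cite{Va}, since
the two Frobenius eigenvalues there have the same absolute value.

\subsection*{Two congruent representations of rank 8}

Apply Theorem~\ref{curve} to $K(\zeta_3)$ and a reduction of $\rho_{X,2}$.
Let $\mathcal P$ contain $2$, the primes below the ramified places of
$\rho$, and one more prime. We obtain $F$ and $E$. Write $\rho_E$ for the
representation on $H^1(E_{\bar F},\Q_2)$. Let $T_\rho$ and $T_E$ be the sets
of places of $F$ at which $\rho$ and $\rho_E$ have a non-zero monodromy
operator. Then $T_\rho\subsetneq T_E$, and $T_E$ contains the places above
$2$.

Choose $h\in F^\times$ with negative valuation at the places of
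$T_E-T_\rho$, and with valuation zero at all other finite places. Let $E'$
be an elliptic curve with $j$-invariant $(h+16)^3/h$. This is the
parametrization of $X_0(2)$, so $E'$ has a rational point of order $2$. It
is potentially multiplicative exactly on $T_E-T_\rho$. So at every finite
place, $\rho\otimes\rho_{E'}$ and $\rho_E\oplus\rho_E$ have monodromy
operators of the same Jordan type.

Choose a prime $l\equiv1\pmod 8$, unramified in $F$, modulo which $2$ is a
fourth power. Let $N_2\subset N_4$ be the real subfields of $\Q(\zeta_l)$ of
degrees $2$ and $4$, and put $M=FN_2$ and $M'=FN_4$. Fix an embedding
$\iota:\Q(\zeta_3)\to\overline\Q_2$ and an integer $H\ge5$. We choose two
algebraic characters:
\begin{itemize}
\item $\theta$, of the field $N_2(\zeta_3)$, with weights $(0,H)$ at the
embeddings above $\iota$, the weights at conjugate embeddings adding up to
$H$;
\item $\theta'$, of the field $N_4(\zeta_3)$, with weights $(0,H,3,H+3)$, in
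cyclic order, at the embeddings above $\iota$, the weights at conjugate
embeddings adding up to $H+3$.
\end{itemize}
These exist because the fields are CM. After twisting by characters of
finite order, both have trivial reduction. Put
$$r=\rho\otimes\rho_{E'}\otimes\Ind_{G_M}^{G_F}\theta,\qquad
r'=\rho_E\otimes\Ind_{G_{M'}}^{G_F}\theta' .$$
At every embedding, both have the weights
$$0,\ 1,\ 3,\ 4,\ H,\ H+1,\ H+3,\ H+4 .$$
We check the hypotheses of Theorem~\ref{lift}, beginning with the last two.

A ratio $\chi$ of two conjugates of $\theta$, or of $\theta'$, has non-zero
weights, and $\chi\chi^c$ has finite order. The same is true of
$\theta'_0\theta'_2/\theta'_1\theta'_3$, where the $\theta'_i$ are the
conjugates of $\theta'$ in cyclic order. So all these characters have
infinite order over $M'F_\infty$. Also $M'$ is linearly disjoint from
$F_\infty$ over $F$. Hence both induced representations are irreducible on
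$G_{F_\infty}$. Further, a general element of each component of the Zariski
closure of $(\Ind\theta')(G_{F_\infty})$ has distinct eigenvalues.

On $G_{F_\infty}$, the Zariski closure of the image of $\rho_E$ is $SL_2$.
That of $(\rho,\rho_{E'})$ is $SL_2\times SL_2$, because the monodromy
operators differ on $T_E-T_\rho$. The induced representations are
potentially abelian, so these groups split off from them. This gives
hypothesis~3.

Consider the kernel in $G_{M'}$ of the adjoint representations of $\rho$,
$\rho_E$, $\rho_{E'}$ and of all the ratios $\chi$. If $\epsilon$ had finite
image on it, then on an open subgroup $\log\epsilon$ would be a
$\Q_2$-linear function of the $\log\chi$. This is impossible, as $c$ fixes
the former and negates the latter. This gives hypothesis~4.

Since $E$ is modular and $M'/F$ is cyclic, $r'$ is automorphic by base
change and automorphic induction \cite{AC}. It is pure at every place, which
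gives hypothesis~1.

The semisimplified reductions of $r$ and $r'$ both consist of four copies of
that of $\rho$. The condition at places not above $2$ holds by the choice of
$E'$. Let $v|2$. It splits completely in $M'$. So $\Ind\theta$ restricts to
$\chi_1\oplus\chi_2$, where $\chi_1$ has weight $0$ above $\iota$ and weight
$H$ above $\iota c$, and $\chi_2$ has these weights interchanged. Let
$\mu_1,\mu_2$ be crystalline characters of $G_{F_v}$ of the same kind, with
$3$ in place of $H$. The four characters in $\Ind\theta'$ have the same
weights as the products $\mu_i\chi_j$. So on an open subgroup they agree
with these products up to unramified twists. Put
$$V=\rho\otimes\rho_{E'},\qquad V'=\rho_E\otimes(\mu_1\oplus\mu_2).$$
Both have weights $\{0,1,3,4\}$ and Jordan type $(2,2)$, and neither depends
on $H$. If $H$ is large, two applications of Theorem~\ref{local} give
$$r|_{G_{F_v}}=V\chi_1\oplus V\chi_2\ \sim\ V'\chi_1\oplus V\chi_2
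\ \sim\ V'\chi_1\oplus V'\chi_2\ \sim\ r'|_{G_{F_v}} .$$
This gives hypothesis~2, and we conclude that $r$ is automorphic.

\subsection*{Removing the auxiliary factors}

Since $r$ is induced from $M$, the base change to $M$ of its automorphic
representation is a sum of two cuspidal representations of $GL_4$
\cite{AC}. After twisting, one of them corresponds to
$(\rho\otimes\rho_{E'})|_{G_M}$. Let $\Pi$ be its unitary normalization. It
is self-dual, and its parameter at each infinite place is the sum of the
characters $(z/\bar z)^{\pm1}$ and $(z/\bar z)^{\pm2}$. Kim's exterior square
$\wedge^2\Pi$ has the Satake parameters of
$$\ad^0\rho\oplus\ad^0\rho_{E'} .$$

By the theorem of Asgari and Raghuram \cite{AR}, a self-dual cuspidal
representation of $GL_4$ is induced from a quadratic extension, or is an Asai
transfer, or is a transfer from $GSp_4$, or is a product
$\pi_1\boxtimes\pi_2$ of cuspidal representations of $GL_2$.

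The joint monodromy group of $\rho$ and $\rho_{E'}$ contains
$SL_2\times SL_2$. So neither $\Pi$ nor $\wedge^2\Pi$ is fixed by a
non-trivial twist, and this excludes the first two cases. In the third case
the similitude character fixes $\Pi$, so it is trivial, and
$\wedge^2\Pi=1\boxplus\Pi_5$. The exponents of $\Pi_5$ at infinity are
$0,\pm1,\pm3$. Its cuspidal constituents are therefore regular algebraic up
to twist, and have Galois representations \cite{Sch}. Then
$\ad^0\rho\oplus\ad^0\rho_{E'}$ would contain the trivial representation,
which is false. Hence $\Pi=\pi_1\boxtimes\pi_2$.

At each infinite place $w$, the parameter of $\pi_i$ is the sum of the
characters $\nu_w\cdot(z/|z|)^{\pm k_w}$, with $k_w\in\{1,3\}$. The square of
$\prod_w\nu_w$ is the infinite part of the central character. So
$\prod_w\nu_w$ is trivial on a subgroup of finite index in the units, and by
Chevalley's theorem it is the infinite part of a Hecke character. After
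twisting, each $\pi_i$ is regular algebraic. Its Galois representation $r_i$
is de Rham by \cite{AHTW}, and
$$\ad^0r_1\oplus\ad^0r_2\cong(\ad^0\rho\oplus\ad^0\rho_{E'})|_{G_M}.$$
It follows that $\rho|_{G_M}\cong r_i\otimes\chi$ for some $i$ and some
character $\chi$. This character is de Rham, so it comes from an algebraic
Hecke character. Thus $\rho|_{G_M}$ is automorphic, and Theorem~\ref{main}
follows. \hfill$\square$

\begin{remark}\label{galois}
The threefold entered only through $\rho_{X,2}$. Writing $k$ in place of $3$
in the weights, the same argument proves the following. Let $K$ be a CM or
totally real field, and let $\rho:G_K\to GL_2(\Q_2)$ be continuous, absolutely
irreducible and unramified almost everywhere. Suppose that $\rho$ is de Rham
above $2$, with weights $\{0,k\}$ at every embedding, for some $k\ge2$. Then
$\rho$ is automorphic.
\end{remark}

\section{Applications to known examples}

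Cynk, Sch\"utt and van Straten \cite{CSvS} found rigid double octics over
$\Q(\sqrt5)$ and $\Q(\sqrt{-3})$, and proved them modular by comparing point
counts with Hecke eigenvalues. Theorem~\ref{main} applies to both, and to
every other rigid double octic or rigid fibre product of elliptic surfaces
defined over a CM field, with nothing to be checked.

If $K$ is imaginary quadratic, the numbers $t_3(v)$ are the Hecke eigenvalues
of a Bianchi eigenform of weight $4$, whose level is divisible only by places
of bad reduction. For every $K$ in the theorem, the $L$-function of $H^3(X)$,
completed with the Euler factors of $\pi$ at the bad places, is entire and has
a functional equation relating $s$ and $4-s$.

\begin{remark}
The theorem does not give the exact level of the form, so identifying the form
in an example still takes a computation. Rigidity can also be relaxed:
Remark~\ref{galois} applies to any absolutely irreducible two-dimensional
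constituent, with weights $\{0,3\}$, of the $\Q_2$-cohomology of a threefold
over a CM field.
\end{remark}

\end{document}
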